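\documentclass[12pt]{article}
\usepackage{amsfonts,amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\theoremstyle{plain}
\newtheorem{main}{Theorem}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{crr}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{assu}{Assumption}

\newcommand{\step}[2]{\par\smallskip\noindent{\bf Step #1.} {\it #2}\par\noindent\ignorespaces}
\def\from{\colon}
\def\C{\mathbf{C}}
\def\Ch{\widehat{\mathbf{C}}}
\def\D{\mathbf{D}}
\def\T{\mathbf{T}}
\def\WW{\mathcal{W}}
\def\MM{\mathcal{M}}
\def\ol{\overline}
\def\wt{\widetilde}
\def\eps{\varepsilon}
\DeclareMathOperator{\cp}{cap}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Imp}{Imp}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\inte}{int}

\title{Bounded attracting and parabolic basins\\ are Jordan domains}
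\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the bounded periodic Fatou components of entire functions. We show that the attracting and parabolic ones are Jordan domains, as conjectured by Bergweiler, Fagella and Rempe-Gillen. The map only needs to be holomorphic near the filled closure of the basin. We also show that the statement fails for Siegel disks of transcendental entire functions.
\end{abstract}

\section{Introduction and basic properties}

This article is about the boundary of bounded Fatou components, under no hypothesis on the singular values. The main result is

\begin{main}\label{th:entire}
A bounded Fatou component of an entire function which is eventually mapped to an attracting or parabolic basin is a Jordan domain.
\end{main}

It follows from a local statement. The {\it fill} of a compact set in $\C$ is its union with the bounded components of its complement. Let $f$ be holomorphic on an open set $O\subset\C$, and let $p$ be a fixed point which is attracting, or parabolic with multiplier $1$. The {\it basin} of $p$ is the set of points near which all the iterates are defined and converge uniformly to $p$. An {\it immediate basin} is an invariant component of this open set.

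\begin{main}\label{th:local}
Let $B$ be a bounded immediate basin of $f\from O\to\C$. If the fill of $\ol B$ is contained in $O$, then $B$ is a Jordan domain.
\end{main}

The remaining type of bounded periodic component is a true exception.

\begin{main}\label{th:siegel}
There is a transcendental entire function with a bounded Siegel disk whose boundary is not locally connected. Its rotation number can be taken to be non-Brjuno.
\end{main}

Roesch~\cite{Ro} proved Theorem~\ref{th:entire} for the parabolic basin of $z+az^2+z^3$, and Roesch and Yin~\cite{RY} proved it for all polynomials. The transcendental case is the conjecture stated in the introduction of~\cite{BFR}. It was known under hyperbolicity or geometric finiteness assumptions \cite{BFR,ARS}, and for cosine maps with bounded postcritical set~\cite{QW}; see also~\cite{BFJK}. An unbounded immediate basin of a transcendental entire function is never a Jordan domain~\cite{BW}. Theorem~\ref{th:local} also shows that an invariant attracting or parabolic basin of a rational map is a Jordan domain whenever the complement of its closure is connected and non-empty. The fill cannot be replaced by $\ol B$, as the basin of infinity of $z^2-1$ shows after a M\"obius change of coordinate. Ch\'eritat~\cite{Ch} obtained Siegel disks as in Theorem~\ref{th:siegel} for maps defined on a subset of the plane. Theorem~\ref{th:siegel} does not settle the case of Siegel disks of polynomials, which remains open (see~\cite{DLZ}).

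In our setting there are no external rays, and we use no puzzle. In section~\ref{s:access} we separate the impressions of the prime ends of $B$. In section~\ref{s:widths} we replace moduli of puzzle annuli by widths between parts of $\partial B$, as Dudko and Lyubich~\cite{DL} do for Siegel disks, and we show that they can be pulled back by a map which is only locally defined. Preperiodic angles are treated in section~\ref{s:preper}. Theorems~\ref{th:entire} and~\ref{th:local} are proved in section~\ref{s:words}. There the Quasi-Additivity Law and the Covering Lemma~\cite{KL1} are combined following Kahn and Lyubich~\cite{KL2}, but a simple nest of words replaces the enhanced nest of \cite{KSS} used in \cite{KS,RY}. Section~\ref{s:siegel} is independent and contains the proof of Theorem~\ref{th:siegel}.

\vskip 1em
We refer to \cite{Mi} for dynamics and to \cite{GM,Po} for harmonic measure and prime ends. Until the end of section~\ref{s:words} we make the following assumption.

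\begin{assu}
The map $f$ and the basin $B$ are as in Theorem~\ref{th:local}, and $0\in B$.
\end{assu}

Let $K$ be the fill of $\ol B$, let $W=\Ch\setminus K$ and $X=K\setminus B$. No point of $\partial B$ is in the basin, so $f\from B\to B$ is proper. By the maximum principle $f(K)\subset K$. The iterates are therefore normal on $\inte K$, and $B$ is a component of $\inte K$ by Vitali's theorem. Hence $B$ is simply connected and
$$\partial B=\partial W .$$
Let $\phi\from\D\to B$ be a Riemann map with $\phi(0)=0$. As $B$ contains a critical point, $\phi^{-1}\circ f\circ\phi$ is a Blaschke product of degree $d\ge2$. Its Julia set is the unit circle; in the parabolic case this holds because the hyperbolic distance between consecutive points of an orbit tends to $0$. So on the circle it is topologically conjugate to $m(t)=dt$ on $\T=\mathbf R/\mathbf Z$. We use this conjugacy to label the prime ends of $B$ by {\it angles} $t\in\T$, and we denote by $\Imp(t)$ the impression of the prime end $t$. The impressions are continua which cover $\partial B$, and $f(\Imp(t))\subset\Imp(m(t))$.

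The letter $C$ denotes constants depending only on $f$ and $B$. Any further dependence is indicated in brackets.

\section{Accesses from both sides.}\label{s:access}

\begin{prop}\label{p:pi}
There is a continuous map $\pi\from X\to\T$ with the following properties, where $X_I=\pi^{-1}(I)$.
\begin{enumerate}
\item $f(X)\subset X$ and $\pi\circ f=m\circ\pi$ on $X$.
\item Each fibre $X_t$ is connected, and $X_t\cap\partial B=\Imp(t)$.
\item A Jordan curve made of a crosscut of $B$ and a crosscut of $W$, whose two points on $\partial B$ have angles $s$ and $t$, separates $X_{(s,t)}$ from $X_{(t,s)}$.
\end{enumerate}
\end{prop}

\begin{crr}\label{c:enough}
For a closed arc $I\neq\T$, the set $X_I$ is a full continuum. If every impression is a point, then $B$ is a Jordan domain.
\end{crr}

\begin{proof}
The set $X_I$ is connected because $\pi$ is continuous on a compact set and has connected fibres. Its complement is connected because $\partial B=\partial W$. If the impressions are points, then $\phi$ extends continuously to $\ol\D$, and the extension is injective by (2).
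\end{proof}

\begin{proof}[Proof of Proposition~\ref{p:pi}]
The harmonic measure argument of Step~2 is in the spirit of Eremenko and Levin~\cite{EL}.

\step{1}{There is a fixed point $z\in\partial B$, accessible from $B$, which is repelling or parabolic with multiplier $1$.}
If $B$ is parabolic, take $z=p$. Otherwise the Blaschke product has a repelling fixed point on the circle, and an invariant curve in $\D$ issued from it. The image of this curve by $\phi$ lands at a point $z$ as required, by the usual argument for fixed rays \cite[\S18]{Mi}, which only uses $f$ near $\ol B$.

\step{2}{The point $z$ is accessible from $W$.}
If $z$ is repelling, let $D$ be a small punctured disk in a linearizing coordinate $\zeta$, with the metric $|d\zeta/\zeta|$.

Suppose that $z$ is parabolic. Its basin misses $\partial B$: otherwise it would meet $B$, so that $z=p$ and a point of $\partial B$ would lie in the basin of $p$. Hence each immediate basin of $z$ lies in $W$ or in $K$. If one lies in $W$ we are done. If not, $W$ meets a small repelling petal $D$, which is a half-plane in the Fatou coordinate $\zeta$, and $W\cap D$ lies in a horizontal strip. We give $D$ the metric $|d\zeta|$.

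In both cases let $y$ be the distance to the boundary of $D$ in this metric, and let $h\from D\to D$ be the inverse branch of $f$ at $z$. Then $y\circ h=y+a$ with $a>0$, and $W\cap\{y<an\}$ has area $O(n)$. Since $f(K)\subset K$, we have $h(W\cap D)\subset W$.

Let $G$ be the Green function of $W$, extended by $0$ on $K$. The function $G\circ f$ is subharmonic near $K$ and vanishes on $K$. So $G\circ f\le AG$ near $K$ for some $A\ge1$. Fix $w\in W\cap D$ and let $w_j=h^j(w)$. Then $G(w_j)\ge A^{-j}G(w)$.

Let $W_j$ be the component of $W\cap D$ containing $w_j$, and assume that these components are all distinct. For each $n$ there is $j\in(2n,3n]$ such that $W_j\cap\{y<an\}$ has area $O(1)$. If $\theta(y)$ is the length of the section of $W_j$ at height $y$, the Cauchy--Schwarz inequality gives $\int_0^{an}dy/\theta(y)\ge cn^2$ with $c>0$. The function $G$ vanishes on the part of $\partial W_j$ where $y>0$. The Carleman--Tsuji estimate of harmonic measure (see \cite{GM}) thus gives
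$$G(w_j)=O\Big(\exp\Big(-\pi\int_0^{an}\frac{dy}{\theta(y)}\Big)\Big)=O(e^{-cn^2}).$$
This contradicts the lower bound. So $W_i=W_j$ for some $i<j$. A path in $W_i$ from $w_i$ to $w_j$, followed by its images under the iterates of $h^{j-i}$, is a path in $W$ converging to $z$.

\step{3}{The impressions are pairwise disjoint.}
Call $t$ {\it good} if a path of $B$ converging to the prime end $t$ lands at a point accessible from $W$. By Lindel\"of's theorem this point $z_t$ depends only on $t$. There is a good angle by Steps~1 and~2. The preimages of a good angle are good, since both paths can be lifted and $f(K)\subset K$. So good angles are dense.

Distinct good angles $s,t$ satisfy $z_s\neq z_t$. Otherwise the images of the two radii form a Jordan curve in $B\cup\{z_t\}$. Its inside misses $W$, hence misses $\partial W=\partial B$. So $\phi$ tends to $z_t$ along an arc of the circle, which is impossible.

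Now join $z_s$ to $z_t$ by a crosscut of $B$ and by a crosscut of $W$. The two parts of $B$ lie on different sides of the resulting Jordan curve. So an impression with angle in $(s,t)$ and one with angle in $(t,s)$ can only meet at $z_s$ or $z_t$. Changing $s$ and $t$, we see that they do not meet.

\step{4}{Definition of $\pi$.}
Put $\pi=t$ on $\Imp(t)$. A component $H\ne B$ of $\inte K$ misses all the curves of Step~3. So $\pi$ is constant on $\partial H$, and we give it the same value on $H$. Then (2) and (3) hold. By (3), the part of $X$ on one side of such a curve contains $X_{(s,t)}$ and is contained in $X_{[s,t]}$. Hence $\pi$ is continuous. Finally, $f(H)$ is a component of $\inte K$ whose boundary lies in one impression. So $f(H)\neq B$, and (1) follows.
\end{proof}

\section{Widths.}\label{s:widths}

For a compact subset $\Lambda$ of a domain $V$, let $\cp(\Lambda,V)$ be the least Dirichlet energy of a function equal to $1$ on $\Lambda$ and to $0$ on $\partial V$. The minimizer is called the {\it potential}. If $V\setminus\Lambda$ is an annulus, $\cp(\Lambda,V)$ is the inverse of its modulus.

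\begin{thm}[Kahn--Lyubich \cite{KL1}]\label{t:KL}
Let $U,V,V'$ be hyperbolic simply connected domains.

{\rm Quasi-Additivity Law.} Let $\Lambda_1,\dots,\Lambda_\ell\subset V$ be disjoint full continua. Then either $\sum_j\cp(\Lambda_j,V)\le C(\ell)$, or
$$\Big(\sum_j\cp(\Lambda_j,V)\Big)^2\le 2\cp\Big(\bigcup_j\Lambda_j,V\Big)\sum_j\cp\Big(\Lambda_j,V\setminus\bigcup_{i\ne j}\Lambda_i\Big).$$

{\rm Covering Lemma.} Let $F\from U\to V$ be holomorphic and proper of degree $D$, and let $\Lambda\subset V'\subset V$ with $\Lambda$ a full continuum. Let $\wt\Lambda$ be a component of $F^{-1}(\Lambda)$, and let $D'$ be the degree of $F$ on the component of $F^{-1}(V')$ containing it. Then for $0<\eta\le1$,
$$\cp(\wt\Lambda,U)\le\max\big\{\eta\cp(\Lambda,V'),\ 2D'^2\eta^{-1}\cp(\Lambda,V),\ C(\eta,D)\big\}.$$
\end{thm}

These are stated in \cite{KL1} for Jordan disks. The form above follows by approximating the continua from outside and the domains from inside.

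\begin{dfn}
For open arcs $I\Subset J$ of $\T$ with $\ol J\neq\T$, let $\Omega_J=\Ch\setminus X_{\T\setminus J}$. The {\it width} of the pair is $\WW(I,J)=\cp(X_{\ol I},\Omega_J)$.
\end{dfn}

The width increases with $I$ and decreases when $J$ grows. Since $\pi$ is uniformly continuous,
\begin{equation}\label{e:far}
\dist(I,\T\setminus J)\ge\delta\quad\Longrightarrow\quad\WW(I,J)\le C(\delta).
\end{equation}
For $|J|\le1/2$ the diameter of $X_{\T\setminus J}$ is bounded below. So Teichm\"uller's estimate for annuli gives
\begin{equation}\label{e:teich}
\WW(I,J)\le A\quad\Longrightarrow\quad\diam X_{\ol I}\le C(A)\,\dist(X_{\ol I},X_{\T\setminus J}).
\end{equation}

A {\it cut} is an arc from $0$ to $\infty$ which runs in $B$, crosses $\partial B$ at one point, and then runs in $W$. Its angle is the angle of that point. Fix two cuts $\Sigma_1,\Sigma_2$ with angles $\alpha_1\ne\alpha_2$. Fix $\delta_0<1/2$ such that every arc of length at most $\delta_0$ is at distance at least $\delta_0$ from $\alpha_1$ or from $\alpha_2$.

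\begin{dfn}
A {\it chain} is a sequence of open arcs $J_0,\dots,J_n$ such that $m\from J_k\to J_{k+1}$ is a homeomorphism and $|J_n|\le\delta_0$. Its {\it order} is the largest number of these arcs having a common point. For an arc $I\subset J_n$, we denote by $I_k$ the corresponding subarc of $J_k$.
\end{dfn}

\begin{prop}\label{p:pull}
Let $J_0,\dots,J_n=J$ be a chain of order at most $M$, and let $I\Subset J$. Then
\begin{equation}\label{e:pull}
\WW(I_0,J_0)\le C(M)\big(\WW(I,J)+1\big).
\end{equation}
If moreover $I\Subset I'\subset J$ and the chain $(I'_k)$ has order at most $M'$, then for $0<\eta\le1$,
\begin{equation}\label{e:cover}
\WW(I_0,J_0)\le C(M')\big(\eta\,\WW(I,I')+\eta^{-1}\WW(I,J)\big)+C(M,\eta).
\end{equation}
\end{prop}

Pull-backs by $f$ may leave its domain of definition. We therefore extend $f$ to the sphere, at the cost of some dilatation away from $X$.

\begin{lem}\label{l:model}
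There is a quasiregular map $g$ of $\Ch$, equal to $f$ near $X$, with the following properties: $g^{-1}(\infty)=\{\infty\}$, $g(0)=0$, the map $g\from B\to B$ has degree $d$ and no critical point other than $0$, and all critical values of $g$ lie in $X\cup\{0,\infty\}$.
\end{lem}

\begin{proof}
A function holomorphic near the closure of an analytic Jordan domain can be written on this domain as $P\circ\iota$, with $P$ a polynomial and $\iota$ univalent (Lowther, Speyer, Richards; see \cite{RiY}). Write $f$ in this way near $K$, and extend a restriction of $\iota$ to a quasiconformal homeomorphism of $\Ch$ fixing $\infty$.

Let $K^+\supset K$ be an analytic Jordan domain such that $\ol{K^+}\setminus K$ contains no critical value of $P$. The component of $(P\circ\iota)^{-1}(K^+)$ containing $K$ is a Jordan domain. Put $g=P\circ\iota$ on it. Extend $g$ to its complement as a quasiregular covering of $\Ch\setminus K^+$ branched only at $\infty$. The finite critical values now lie in $K$.

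Next let $B_0\Subset B$ be an analytic Jordan domain containing $0$, $f(0)$ and the critical values which lie in $B$. The components of $g^{-1}(B_0)$ are Jordan domains whose closures miss $X$. Exactly one of them lies in $B$, and it contains $0$. On each component, replace $g$ by a quasiregular covering of $B_0$ with the same boundary values, branched only over $0$. On the component in $B$, choose $0$ as the branch point.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{p:pull}]
\step{1}{Choice of the domains.}
Choose $i$ with $\dist(\alpha_i,J)\ge\delta_0$. Let $V$ be the component of $\Omega_J\setminus\Sigma_i$ containing $X_J$. It is simply connected and contains neither $0$ nor $\infty$.

Let $u_i$ be the continuous function equal to $1$ on $X_t$ for $\dist(t,\alpha_i)\ge\delta_0$, equal to $0$ on $X_t$ for $\dist(t,\alpha_i)\le\delta_0/2$, and harmonic elsewhere. Then $u_i\le1-c$ on $\Sigma_i$, for a constant $c>0$. The potential $u$ of $(X_{\ol I},\Omega_J)$ satisfies $u\le u_i$. Testing with $(u-1+c)_+/c$ we get
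$$\cp(X_{\ol I},V)\le c^{-2}\,\WW(I,J).$$
In the same way, the component $V'\subset V$ of $\Omega_{I'}\setminus\Sigma_i$ containing $X_{I'}$ satisfies $\cp(X_{\ol I},V')\le c^{-2}\,\WW(I,I')$.

\step{2}{Let $V_n=V$, and let $V_k$ be the component of $g^{-1}(V_{k+1})$ containing $X_{J_k}$. Then $V_k\cap X=X_{J_k}$, and $g^n\from V_0\to V$ has degree $D\le C(M)$.}
Since $g^{-1}(\infty)=\{\infty\}$, each $V_k$ is simply connected. Assume that $V_{k+1}\cap X=X_{J_{k+1}}$ and that $V_{k+1}$ misses a cut of angle $t$. The inner part of this cut has $d$ lifts in $B$. They land at the $d$ distinct points $z_{t'}$ with $m(t')=t$. Continuing each of them by a lift of the outer part, we get $d$ cuts which meet only at $0$ and $\infty$. The domain $V_k$ misses these cuts. By Proposition~\ref{p:pi}(3), the angles of its points in $X$ lie between two consecutive preimages of $t$. Hence $V_k\cap X=X_{J_k}$, and the induction continues.

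The map $g\from V_k\to V_{k+1}$ is a homeomorphism unless $V_{k+1}$ contains a critical value, which then lies in $X_{J_{k+1}}$. Each critical value does so for at most $M$ indices, so $D\le C(M)$. Likewise, the degree on the corresponding pull-back of $V'$ is at most $C(M')$.

\step{3}{Let $\sigma_k$ be the pull-back of the standard conformal structure by $g^k$, and let $\kappa_k$ be the capacity of $(X_{\ol{I_0}},V_0)$ for $\sigma_k$. Then $\kappa_0\le\kappa_n+C(M)$.}
Let $A$ be a compact set disjoint from $X$ outside of which $g$ is holomorphic. Let $\chi$ be a function, smooth for $\sigma_1$, equal to $1$ on $A$ and to $0$ near $X$. Let $\mu$ be the image by $\pi$ of the sum of the harmonic measures of $(B,0)$ and $(W,\infty)$ for $\sigma_1$.

Fix $k<n$, and let $u$ be the potential of $(X_{\ol{I_0}},V_0)$ for $\sigma_{k+1}$. All integrals below are taken on $V_0$ with the structure $\sigma_{k+1}$. The structures $\sigma_k$ and $\sigma_{k+1}$ coincide outside $g^{-k}(A)$, and their relative dilatation is bounded by that of $g$. So, with $\chi_k=\chi\circ g^k$,
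$$\kappa_k\le\kappa_{k+1}+C\int\chi_k^2|\nabla u|^2 .$$
The map $g^k\from(V_0,\sigma_{k+1})\to(V_k,\sigma_1)$ is holomorphic and proper, of degree at most $D$. Put
$$u^*(z)=\max\{u(x)\mid x\in V_0,\ g^k(x)=z\}\quad\text{on }V_k,\qquad u^*=0\quad\text{elsewhere.}$$
This function is continuous, at most $1$, and subharmonic for $\sigma_1$ on $B\cup W$. By Step~2 it vanishes on $X\setminus X_{J_k}$. The maximum principle and Harnack's inequality give $u^*\le C\mu(J_k)$ on the support of $\chi$. Hence $u\le C\mu(J_k)$ on the support of $\chi_k$.

The function $u\chi_k^2$ has finite energy and vanishes on $\partial V_0$ and near $X_{\ol{I_0}}$. It is therefore orthogonal to $u$ for the Dirichlet product. This gives Caccioppoli's inequality
$$\int\chi_k^2|\nabla u|^2\le4\int u^2|\nabla\chi_k|^2\le CD\,\mu(J_k)^2 .$$
As $\mu$ has mass $2$, we have $\sum_k\mu(J_k)^2\le4M$. The claim follows by summing over $k$.

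\smallskip\noindent{\bf End of the proof.}
Since $V_0\subset\Omega_{J_0}$, we have $\WW(I_0,J_0)\le\kappa_0\le\kappa_n+C(M)$. The map $g^n\from(V_0,\sigma_n)\to V$ is holomorphic of degree $D$. So $\kappa_n\le D\cp(X_{\ol I},V)$, which gives~\eqref{e:pull}. The Covering Lemma, applied to this map and to $X_{\ol I}\subset V'\subset V$, gives~\eqref{e:cover}.
\end{proof}

\section{Local connectivity at the preperiodic angles.}\label{s:preper}

\begin{lem}\label{l:side}
Let $a\in\T$ be preperiodic under $m$, and let $\lambda>1$. For all small $\delta>0$,
$$\WW\big((a+\delta,a+\lambda\delta),\,(a+\delta/2,a+2\lambda\delta)\big)\le C(a,\lambda).$$
The same holds on the left of $a$.
\end{lem}

\begin{proof}
Iterate the larger arc as long as $2\lambda\delta d^k\le\delta_0$. Its images are $m^k(a)+d^k(\delta/2,2\lambda\delta)$, and $m^k(a)$ takes finitely many values. So the chain has order at most $C(a,\lambda)$. The last pair has width at most $C(\lambda)$ by~\eqref{e:far}. Now apply~\eqref{e:pull}.
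\end{proof}

\begin{prop}\label{p:preper}
If $a$ is preperiodic, then $\Imp(a)$ is a point.
\end{prop}

\begin{proof}
A continuum which is mapped to a point by $f$ is a point. So we may assume that $m^q(a)=a$. Let $L_\delta=X_{[a+\delta,\,a+d^q\delta]}$. Its distance to $X_a$ tends to $0$ with $\delta$, because $\pi$ is continuous on a compact set. By Lemma~\ref{l:side} and~\eqref{e:teich}, $\diam L_\delta\to0$.

For $x\in X_{a+\delta}$, both $x$ and $f^q(x)$ lie in $L_\delta$. So the continuum $\bigcap_{\delta>0}\ol{X_{(a,a+\delta]}}$ consists of fixed points of $f^q$. It is thus a single point $z^+$. In the same way we get a point $z^-$ on the left of $a$.

The radial limits of $\phi$ therefore tend to $z^+$ and $z^-$ on the two sides of the point of angle $a$. By the Poisson formula, $\phi$ has limits along the segments ending at this point, and they fill the open segment $(z^-,z^+)$. Lindel\"of's theorem forces $z^+=z^-$. By the Poisson formula again, $\phi$ has a limit at this point.
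\end{proof}

\section{Return words.}\label{s:words}

We identify a finite word $v$ in the letters $0,\dots,d-1$ with the open arc of the angles whose expansion in base $d$ begins with $v$. In this section $|v|$ is the number of letters of a word, and positions are counted from $0$. The map $m$ deletes the first letter. Two words are disjoint arcs unless one is a prefix of the other. A word is {\it admissible} if it contains two different letters and $d^{-|v|}\le\delta_0$.

A {\it return word} of $w$ is a word which begins and ends with $w$ and contains exactly two occurrences of $w$. If $w$ is admissible, its return words are compactly contained in $w$. Indeed, a return word of the form $w0\cdots0$ would force $w=0\cdots0$, and similarly for the letter $d-1$.

Let $u$ be an admissible suffix of $v$. The suffixes of $v$ of length at least $|u|$ form a chain, whose order we denote by $\ord(v,u)$. Suffixes with a common point are prefixes of the longest of them, and each one ends with $u$. Hence
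\begin{equation}\label{e:occ}
\ord(v,u)\le\text{ the number of occurrences of $u$ in $v$.}
\end{equation}
If $u'$ is an intermediate suffix, then $\ord(v,u)\le\ord(v,u')+\ord(u',u)$. In particular, if $v$ ends with a return word $r$ of $u$, then
\begin{equation}\label{e:occ2}
\ord(v,u)\le2+\text{ the number of occurrences of $r$ in $v$.}
\end{equation}

\begin{dfn}
For $w$ admissible, $\MM(w)$ is the supremum of $\WW(r,w)$ over all return words $r$ of $w$.
\end{dfn}

\begin{lem}\label{l:finite}
$\MM(w)$ is finite.
\end{lem}

\begin{proof}
The distance from $r$ to an endpoint of $w$ is a positive multiple of the length $d^{-|r|}$ of the arc $r$. So if $r$ is at a small distance $\delta$ from the left endpoint $a$, then $r\subset(a+\delta,a+2\delta)$. As $a$ is preperiodic, Lemma~\ref{l:side} bounds $\WW(r,w)$. The right endpoint is similar, and the other return words are covered by~\eqref{e:far}.
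\end{proof}

\begin{dfn}
A {\it nest} is a sequence of admissible words $(w_n)_{n\ge0}$ such that $w_{n+1}$ begins and ends with $w_n$, contains exactly three occurrences of $w_n$, and the two return words of $w_n$ which it contains are different. We put $p_n=|w_n|-|w_{n-1}|$.
\end{dfn}

\begin{lem}\label{l:nest}
Let $(w_n)$ be a nest and let $k<n$.
\begin{enumerate}
\item Two occurrences of $w_n$ in any word start at least $p_n$ positions apart.
\item $p_{n+1}\ge2p_n$ and $|w_n|-|w_k|<2p_n$.
\item $w_n$ contains at least $2^{n-k}$ occurrences of $w_k$, and $\ord(w_n,w_k)\le3(n-k)$.
\end{enumerate}
\end{lem}

\begin{proof}
If a second occurrence of $w_n$ started fewer than $p_n$ positions after the first, it would start at the middle occurrence of $w_{n-1}$. The two return words in $w_n$ would then be equal. This proves (1), and (2) follows.

The word $w_n$ contains $w_{n-1}$ at positions $0$ and $p_n$. By (2), the occurrences of $w_k$ in the first copy start before $p_n$. So their number at least doubles from $w_{n-1}$ to $w_n$. The bound on the order follows from~\eqref{e:occ} and subadditivity.
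\end{proof}

\begin{prop}\label{p:bounds}
For every nest, the sequence $\MM(w_n)$ is bounded.
\end{prop}

\begin{proof}
Let $\MM_n=1+\max_{k\le n}\MM(w_k)$. Fix an integer $\ell$, and let $N$ be minimal with $2^{N-1}\ge4\ell$. For $n\ge N$ put
$$w=w_n,\qquad y=w_{n-N},\qquad T=|w|-|y|<2p_n .$$
Let $r$ be a return word of $w_{n+4}$. We estimate $\WW(r,w_{n+4})$.

\step{1}{Reduction to a word with many returns to $w$.}
Delete the first $|w_{n+4}|-|w|$ letters of $r$. This gives a word $v$ which begins and ends with $w$. Since $\ord(w_{n+4},w)\le12$, inequality~\eqref{e:pull} gives
$$\WW(r,w_{n+4})\le C\big(\WW(v,w)+1\big).$$
The last occurrence of $w_{n+3}$ in $r$ starts at a position at least $2p_{n+4}$, so it survives in $v$. Hence $v$ contains at least eight occurrences of $w$. Let $0=t_0<t_1<\cdots$ be their positions. We have $t_{i+1}-t_i\ge p_n$.

\step{2}{Choice of $\ell$ disjoint arcs in one return word of $y$.}
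The word $y$ occurs in $v$ at position $T$. Read the successive return words of $y$ from this position on, and stop as soon as one of them, say $h$, has been read $4\ell$ times.

These $4\ell$ occurrences of $h$ start before $t_4$. Indeed $t_2>T$, and the copy of $w$ at $t_2$ contains at least $4\ell$ occurrences of $w_{n-N+1}$. They all begin with the same return word of $y$, and they start before $t_2+T<t_4$.

So for some $i\in\{1,2,3,4\}$, the interval $(t_{i-1},t_i]$ contains the starting positions $\tau_1,\dots,\tau_\ell$ of $\ell$ of these occurrences of $h$. Let $I'^j$ be the factor of $v$ from $\tau_j$ to the end of the copy of $w$ at $t_i$. Let $I^j$ be the factor from $\tau_j$ to the end of the copy at $t_{i+1}$.

The word $I'^j$ contains $w$ only once, as a suffix. So the arcs $I'^j$ are pairwise disjoint, and $\ord(I'^j,w)=1$. By~\eqref{e:pull},
\begin{equation}\label{e:collar}
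\WW(I^j,I'^j)\le C\MM_n .
\end{equation}
The word $I'^j$ begins with $y$ and contains $y$ at least twice, so it begins with $h$. Thus $I^j\Subset I'^j\subset h\Subset y$ as arcs.

\step{3}{For some $j$ we have $\WW(I^j,y)\le C\MM_n/\sqrt\ell+C(\ell)$.}
Apply the Quasi-Additivity Law to the continua $X_{\ol{I^j}}$ in $\Omega_y$. The capacity of their union is at most $\WW(h,y)\le\MM_n$. The $j$-th term of the last sum is at most $\WW(I^j,I'^j)$, because the other continua and $\partial\Omega_y$ lie outside $\Omega_{I'^j}$. By~\eqref{e:collar},
$$\sum_j\WW(I^j,y)\le C\sqrt\ell\,\MM_n+C(\ell),$$
and the claim follows.

\step{4}{Pull-back.}
Fix this $j$. Let $J_0$, $I'_0$ and $I_0$ be the prefixes of $v$ which end with the copy of $y$ at $\tau_j$, the copy of $w$ at $t_i$, and the copy of $w$ at $t_{i+1}$, respectively. They are the pull-backs of $y$, $I'^j$ and $I^j$ along one chain. Since $\tau_j\ge T$, we have $v\subset I_0\Subset J_0\subset w$ as arcs. So $\WW(v,w)\le\WW(I_0,J_0)$.

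By~\eqref{e:occ}, $\ord(I'_0,I'^j)\le\ord(I'_0,w)\le5$. To bound $\ord(J_0,y)$ we split the chain in two. The suffixes of $J_0$ starting before position $T$ are subarcs of the corresponding suffixes of $w$, so they contribute at most $3N$. The other suffixes contribute at most $4\ell+2$, by~\eqref{e:occ2} and the stopping rule of Step~2.

We can therefore apply~\eqref{e:cover} with $M'=5$, $M=3N+4\ell+2$ and $\eta=\ell^{-1/4}$. With~\eqref{e:collar} and Step~3, it gives $\WW(v,w)\le C\ell^{-1/4}\MM_n+C(\ell)$.

\smallskip\noindent{\bf End of the proof.}
By Step~1, $\MM(w_{n+4})\le C\ell^{-1/4}\MM_n+C(\ell)$, and the first constant does not depend on $\ell$. Fix $\ell$ so large that $C\ell^{-1/4}\le1/2$. Then $\MM(w_{n+4})\le\MM_n/2+C(\ell)$ for all $n\ge N$. Each $\MM_n$ is finite by Lemma~\ref{l:finite}, so the sequence is bounded.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:local}]
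By Corollary~\ref{c:enough} and Proposition~\ref{p:preper}, it remains to treat an angle $\theta$ which is not preperiodic. We identify $\theta$ with its expansion in base $d$. We claim that there are arbitrarily long prefixes $J$ of $\theta$, and longer prefixes $I\Subset J$, with $\WW(I,J)$ bounded.

Some admissible word $w_0$ occurs infinitely often in $\theta$. Suppose that $w_n$ occurs infinitely often. The sequence of its successive return words in $\theta$ is not eventually constant. If some pair of different consecutive return words occurs infinitely often, we use it to define $w_{n+1}$.

Suppose first that this process never stops. Let $J$ and $I$ be the prefixes of $\theta$ ending with the first and the second occurrence of $w_n$. Then $\ord(J,w_n)=1$, so $\WW(I,J)\le C(\MM(w_n)+1)$. This is bounded by Proposition~\ref{p:bounds}.

Suppose now that it stops at $w=w_n$. Then infinitely many different return words $r$ of $w$ occur in $\theta$. Let $J$ be the shortest prefix ending with $r$, and let $I$ be the prefix ending with the next occurrence of $w$. Then $\ord(J,w)\le3$ by~\eqref{e:occ2}, so $\WW(I,J)\le C(\MM(w)+1)$. The claim is proved.

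As the arc $J$ shrinks to $\theta$, the distance from $X_\theta$ to $X_{\partial J}$ tends to $0$. Since $X_\theta\subset X_{\ol I}$, inequality~\eqref{e:teich} shows that $X_\theta$ is a point.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:entire}]
The forward images of a bounded Fatou component are bounded Fatou components. The periodic ones are Jordan domains, by Theorem~\ref{th:local} applied to an iterate. Finally, a bounded component of the preimage of a Jordan domain has locally connected boundary, and it is a Jordan domain by the maximum principle.
\end{proof}

\section{A bounded Siegel disk which is not a Jordan domain.}\label{s:siegel}

As in \cite{Ch}, the map is a limit of maps of finite order. The additional point is to make their domains exhaust the plane. For this we keep a periodic orbit outside a large disk, where the map can be modified freely. We write $\D_r=\{|z|<r\}$ and $R_\alpha(w)=e^{2\pi i\alpha}w$. Riemann maps fix $0$ and have positive derivative there.

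\begin{dfn}
A {\it model of radius $n$} is a pair $(F,Y)$ with the following properties.
\begin{enumerate}
\item $Y$ is the union of the closure of a Jordan domain $E\supset\ol\D$ and of $q$ disjoint arcs. Each arc meets $\ol E$ at one endpoint only. Its other endpoint, the {\it tip}, lies outside $\ol{\D_{n+1}}$ and is accessible from the unbounded component of $\C\setminus(Y\cup\ol{\D_{n+1}})$.
\item $F$ is holomorphic near the fill of $Y\cup\ol{\D_n}$. It maps $E$ conformally onto itself, fixes $0$ with rotation number $p/q$ in lowest terms, and permutes the arcs cyclically.
\end{enumerate}
\end{dfn}

The Riemann map $\phi_E$ of $E$ conjugates $R_{p/q}$ to $F$, so $F^q$ is the identity near $Y$.

\begin{prop}\label{p:step}
Let $(F,Y)$ be a model of radius $n$, let $s<1$ and $\delta>0$. There is a model $(F',Y')$ of radius $n+1$ such that:
\begin{enumerate}
\item $|F'-F|<\delta$ on $\ol{\D_n}$, $\ |\phi_{E'}-\phi_E|<\delta$ on $\ol{\D_s}$, and $E'\subset E$;
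\item its rotation number is $p/q+1/q'$ and has denominator $q'>1/\delta$;
\item some radius of $\D$ contains two points of modulus greater than $s$ whose images by $\phi_{E'}$ are at distance greater than $1$.
\end{enumerate}
\end{prop}

\begin{proof}
Fix $r\in(s,1)$ close to $1$, and then $r'\in(r,1)$ close to $r$.

\step{1}{A linearizing coordinate reaching outside $\ol{\D_{n+1}}$.}
Remove from the arcs of $Y$ short terminal pieces which are permuted by $F$, and call the remaining continuum $Y_0$. Since $F$ has finite order near $Y_0$, this set has arbitrarily thin invariant neighbourhoods $\Delta$ which are analytic Jordan domains. The Riemann map $\varphi$ of $\Delta$ conjugates $R_{p/q}$ to $F$. It tends to $\phi_E$ as $\Delta$ shrinks to $Y_0$, by Carath\'eodory's kernel theorem. Fix $\Delta$ so thin that $\varphi$ is close to $\phi_E$ on $\ol{\D_{r'}}$, and that $F$ is holomorphic near the fill of $\ol\Delta\cup\ol{\D_n}$.

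Let $D^+$ be a closed disk centred at $0$, of radius slightly larger than $n+1$. The last points of $\ol\Delta$ on the $q$ arcs form an orbit. If $\Delta$ is thin enough, they lie outside $D^+$ and on the boundary of the fill of $\ol\Delta\cup D^+$. In the coordinate $w=\rho e^{2\pi it}=\varphi^{-1}(z)$ they are given by $\rho=1$ and $t\equiv t_0 \bmod 1/q$. Put
$$S=\{\rho_0<\rho\le1,\ \ t\in(t_0-a,t_0)\bmod 1/q\},$$
with $\rho_0\in(r',1)$ close to $1$ and $a>0$ small. Removing $\varphi(S)$ from the fill of $\ol\Delta\cup D^+$ leaves a closed Jordan domain $L\supset D^+$. Fix also $\rho_0<\rho_1<\rho_2<\rho_3<1$. The constants in the $O(\cdot)$ below depend only on the choices made so far.

\step{2}{Change of the rotation number.}
Let $\eps=1/q'$, where $q'$ is a multiple of $q^2$. Then $R=R_{p/q+\eps}$ has order $q'$. On a fixed closed Jordan neighbourhood $\Delta_1$ of $\ol\Delta$ we have
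$$G:=\varphi\circ R\circ\varphi^{-1}=F+\eps\xi+O(\eps^2),$$
with $\xi$ holomorphic. Let $\eta>0$ be small. By Runge's theorem, choose a polynomial $\wt\xi$ within $\eta$ of $\xi$ on $\Delta_1$. Then choose $\eps$ small. Then choose a polynomial $\wt F$ within $\eta\eps$ of $F$, on $\Delta_1$ and on a fixed neighbourhood of $\ol{\D_n}$. The polynomial $P=\wt F+\eps\wt\xi$ satisfies $|P-G|\le3\eta\eps$ on $\Delta_1$, and $|P-F|\le\eta$ on $\Delta_1$ and near $\ol{\D_n}$.

Let $\widehat F$ be equal to $G$ on $\varphi(\D_{\rho_2})$ and to $P$ outside $\varphi(\D_{\rho_3})$. On the annulus $A=\varphi(\{\rho_2\le\rho\le\rho_3\})$, interpolate with a fixed partition of unity. The dilatation of $\widehat F$ on $A$ is $1+O(\eta\eps)$. In the coordinate $w$, the map $\widehat F$ is within $O(\eta\eps)$ of $R$. So an orbit starting in $A$ stays for $q'$ steps within $O(\eta)$ of an orbit of $R$, and the angles of the latter are $\eps$-dense. It follows that
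\begin{equation}\label{e:exit}
\text{every orbit starting in $A$ leaves a fixed neighbourhood of $L$ in fewer than $q'$ steps.}
\end{equation}

\step{3}{The new arcs.}
Let $\Gamma$ be a smooth arc in $\D_{\rho_2}$, starting on $\partial\D_r$, along which $\rho$ is strictly increasing. It first makes two full turns around $0$ inside $\D_{r'}$. Then it is radial, with $t=t_0+\eps/4$, from $\rho=r'$ to $\rho=\rho_1$. Then it makes one full turn with $t$ increasing. The $q'$ arcs $\Gamma_j=R^j(\Gamma)$ are disjoint. Let $\Gamma_j^*$ be $\Gamma_j$ stopped at its first point beyond $\rho_1$ where $t\equiv t_0-\eps/2\bmod1/q$.

Assume that $\eps<a/2$. Modulo $1/q$, the radial part of $\Gamma_j$ has angle in $(t_0-1/q,\,t_0-3\eps/4]$, and $R$ adds $\eps$ to the angles. This has two consequences.
\begin{itemize}
\item The arc $\varphi(\Gamma_j^*)$ meets $L$ in an initial subarc and ends in $\varphi(S)$.
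\item If $w\in\Gamma^*_j$ and $\varphi(w)\in L$, then $R(w)$ lies on $\Gamma^*_{j+1}$, before its end. Indeed, either $\rho\le\rho_1$, or the angle of $w$ has not yet passed $t_0-a$, and then the angle of $R(w)$ has not reached $t_0-\eps/2$.
\end{itemize}
By the first property, the union of $L$ and of the arcs $\varphi(\Gamma_j^*)$ is full. So we can prolong these arcs smoothly and disjointly outside $L$, up to their first point on a large circle surrounding this union and $\ol{\D_{n+3}}$.

Let $Z=\ol{\D_{r'}}\cup\bigcup_j\Gamma_j$. Define $\Phi$ on $Z$ to be $\varphi$ on $\ol{\D_{r'}}$ and on the $\Gamma_j^*$, and to map $\Gamma_j\setminus\Gamma_j^*$ onto the $j$-th prolongation. Extend $\Phi$ to a diffeomorphism near $Z$ whose derivative is complex linear at the points of $Z$. We take the extension equal to $\varphi$ near $\ol{\D_{r'}}$ and near the $\Gamma^*_j$, except close to their ends. On a thin $R$-invariant neighbourhood of $Z$, the dilatation of $\Phi$ is at most $1+\eta$. Let $N$ be the image of this neighbourhood.

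By the second property, $\Phi\circ R\circ\Phi^{-1}=G=\widehat F$ near $L\cap\Phi(Z)$. Take $N$ thin enough, and let $N_0$ be a thin enough neighbourhood of $L$. Then $\widehat F$ on $N_0$ and $\Phi\circ R\circ\Phi^{-1}$ on $N$ glue to a quasiregular map on $N_0\cup N$, which we still denote by $\widehat F$.

\step{4}{Straightening.}
We define a conformal structure $\sigma$. On $N$ it is the image of the standard one by $\Phi$, which is invariant. Outside $N_0\cup N$ it is standard. At a point of $N_0\setminus N$ whose orbit leaves this set, it is pulled back from the first exit. At the remaining points it is standard; their orbits avoid $A$ by~\eqref{e:exit}. Thus $\widehat F$ preserves $\sigma$ on $N_0\cup N$. By~\eqref{e:exit}, the dilatation of $\sigma$ is at most
$$(1+O(\eta\eps))^{q'}(1+\eta)=1+O(\eta).$$
Let $\psi$ be the quasiconformal map which integrates $\sigma$ and fixes $0,1,\infty$. It tends to the identity as $\eta\to0$. The map $F'=\psi\circ\widehat F\circ\psi^{-1}$ is holomorphic near the full set $\psi(L\cup\Phi(Z))$, which contains $\ol{\D_{n+1}}$ for small $\eta$. Near $\psi\circ\Phi(Z)$ it is conformally conjugate to $R$.

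Let $D^*\Subset\D_{r'}$ be an $R$-invariant Jordan domain obtained from $\D_r$ by thickening the first two turns of each $\Gamma_j$ into a thin tooth. Put
$$E'=\psi\circ\varphi(D^*),\qquad Y'=\psi\circ\Phi\Big(\ol{D^*}\cup\bigcup_j\Gamma_j\Big).$$
For small $\eta$, the pair $(F',Y')$ is a model of radius $n+1$ which satisfies (2), and $F'$ is close to $F$ on $\ol{\D_n}$. We have $\psi\circ\varphi(\D_r)\subset E'\subset E$, where $r$ is close to $1$ and $\psi\circ\varphi$ is close to $\phi_E$. So the kernel theorem gives (1), and also $\phi_{E'}(\ol{\D_s})\subset\psi\circ\varphi(\D_r)$.

Consider the radius of $\D$ through the preimage by $\phi_{E'}$ of a point at the far end of a tooth. The image of its part beyond modulus $s$ runs through the whole tooth. It therefore passes close to every point of the curve $\phi_E(\partial\D_r)$, which surrounds $\ol\D$. This gives (3).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:siegel}]
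Start from the model of radius $3$ given by $F(z)=-z$, $E=\D_2$ and the arcs $\pm[2,5]$. Apply Proposition~\ref{p:step} repeatedly, with $s_n\nearrow1$ and $\delta_n\to0$. We get maps $F_n$, Riemann maps $\phi_n$, and rotation numbers $p_n/q_n$. Take $s_{n+1}$ larger than the moduli of the two points given by (3) at step $n$. Take the $\delta_n$ so small that the distance in (3) stays greater than $1$ in the limit, and that $q_{n+1}\ge e^{q_n^2}$.

Then $F_n$ converges locally uniformly to an entire function $f$, and $\phi_n$ converges to a univalent map $\phi_\infty\from\D\to\D_2$. The numbers $p_n/q_n$ converge to some $\alpha$ with $0<\alpha-p_n/q_n\le2e^{-q_n^2}$. So $\alpha$ is irrational and is not a Brjuno number. In the limit, $f\circ\phi_\infty=\phi_\infty\circ R_\alpha$.

By (3), $\phi_\infty$ is not uniformly continuous, so it has no continuous extension to $\ol\D$. Hence $f$ is not linear and $\phi_\infty(\D)$ is its whole Siegel disk. This disk is bounded, and its boundary is not locally connected by Carath\'eodory's theorem.

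Finally, $F_n$ is not linear for large $n$. Having finite order near $0$, it is then not a polynomial, so it has a non-zero Taylor coefficient of index greater than $n$. Whenever $F_n$ is not linear, we choose the later $\delta$'s small enough to keep this coefficient away from $0$. Then $f$ is transcendental.
\end{proof}

\end{document}
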